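\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

{\sffamily\bfseries\Large A nearly optimal Erd\H{o}s--Szekeres theorem for two-dimensional arrays}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent\textsf{Abstract. An array of real numbers is monotone if its rows are all nondecreasing or all nonincreasing, and the same holds for its columns. Fishburn and Graham showed that every sufficiently large array has a monotone $n\times n$ subarray. The smallest side length that suffices, $M_2(n)$, is known to lie between a single and a double exponential in $n$, and Buci\'c, Sudakov and Tran asked which is closer to the truth. We prove that $M_2(n)\le 2^{O(n\log^3 n)}$. This matches the lower bound from random arrays up to a factor $\log^2 n$ in the exponent. Moreover, we show that the monotone subarray can be found inside any dense set of entries, with a nearly optimal dependence on the density. The proof is elementary.}

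\medskip
\noindent\textsf{Keywords: Erd\H{o}s--Szekeres theorem; Monotone array; Ramsey number; Ordered matrix; Density theorem.}

\section{Introduction}

Finding a large monotone part in an arbitrary collection of numbers is one of the oldest problems in Ramsey theory. For sequences it was solved by \citet{ES}: any $(n-1)^2+1$ real numbers contain a monotone subsequence of length $n$, and fewer do not suffice. There are several extensions to higher dimensions. For example, \citet{BM} and \citet{Kal} considered sequences of vectors, and \citet{LS} considered high-dimensional permutations.

We study the extension to arrays, due to \citet{FG}. An $N\times N$ array is a function $f:[N]^2\to\mathbb R$, where $[N]=\{1,\ldots,N\}$. The entry $(x,y)$ lies in row $x$ and column $y$. A subarray is the restriction of $f$ to a product $X\times Y$. It is \emph{monotone} if its rows are all nondecreasing or all nonincreasing, and its columns are all nondecreasing or all nonincreasing. Let $M_2(n)$ be the least $N$ such that every $N\times N$ array has a monotone $n\times n$ subarray. The numbers $M_d(n)$ for $d$-dimensional arrays are defined in the same way.

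Earlier bounds are reviewed in Section~\ref{sub:bounds}, and related methods in Section~\ref{sub:methods}. Section~\ref{sub:overview} describes our contribution.

\subsection{Review of bounds for monotone subarrays}\label{sub:bounds}

\citet{FG} proved that $M_d(n)$ is finite. Their upper bound for $M_2(n)$ is a tower of fixed height, and their lower bound, from a random array, is $2^{\Omega(n\log n)}$. \citet{BST} reduced the upper bound to
\[
M_2(n)\le 2^{2^{(2+o(1))n}},
\]
and obtained doubly exponential bounds for $d=3$ and triply exponential bounds for $d\ge4$. They asked for the behaviour of $M_2(n)$, and in particular whether it is closer to exponential or to doubly exponential. \citet{GKS} later obtained a doubly exponential bound in every dimension, as a consequence of a Ramsey theorem for Cartesian products of complete graphs. We are not aware of a published bound on $M_2(n)$ that is better than doubly exponential.

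There is a natural obstacle at this point. To make $k$ given rows monotone on a common set of $n$ columns, one may need a number of columns that is doubly exponential in $k$ \citep{BM,Kal}. A better bound must therefore choose the rows and the columns together.

\subsection{Review of related methods}\label{sub:methods}

Several of our tools have antecedents. \citet{SZ} proved a positive fraction version of the Erd\H{o}s--Szekeres theorem, and Lemma~\ref{lem:blocks} is a crude variant of it. Lemma~\ref{lem:chain} is proved by repeatedly deleting the last point of every line, a standard device for forbidden submatrices \citep{FH}. Its use for predicting one coordinate of a vector from the others resembles the one-inclusion strategy of \citet{HLW}. Fixing a few random rows and keeping the columns that agree with them is a form of dependent random choice \citep{FS}. Finally, nested partitions of an ordered index set were used for ordered Tur\'an problems by \citet{MT} and \citet{JJMM}. The only result that our proofs quote is the Erd\H{o}s--Szekeres theorem itself.

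\subsection{Overview of this paper}\label{sub:overview}

We show that $\log M_2(n)=n^{1+o(1)}$, which answers the question of \citet{BST}. Two ingredients are new. The first is an induction on the precision with which the values are read. It alternates between rows and columns, and its size and density parameters are the same at every step. The second is a gradual passage from one group of $n$ rows to $n$ groups of one row, which makes the exponent nearly linear. In Section~\ref{sec:results} we state the bounds and explain the method. In Section~\ref{sec:aux} we prove four auxiliary lemmas, and in Section~\ref{sec:disc} we discuss what remains open. The main proof is in Appendix~\ref{app:main}. All logarithms are to base 2.

\section{The new bounds}\label{sec:results}

\paragraph{The bound for full arrays}
Random arrays are close to extremal:

\begin{theorem}\label{thm:full}
There is an absolute constant $c$ such that for all $n\ge2$,
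\[
\sqrt{n!}<M_2(n)\le 2^{\,c\,n\log^3 n}.
\]
\end{theorem}
The lower bound is the random construction of \citet{FG}, and we include it for comparison. See Appendix~\ref{app:full} for the proof.

\paragraph{The bound for dense sets of entries}
The upper bound is the case $\rho=1$ of the following result.

\begin{theorem}\label{thm:dense}
There is an absolute constant $c$ with the following property. Let $n\ge2$, $0<\rho\le1$, and
\[
\log N\ge c\,n\log n\,\bigl(\log^2 n+\log(1/\rho)\bigr).
\]
Then for every $f:[N]^2\to\mathbb R$ and every $\Omega\subseteq[N]^2$ with $|\Omega|\ge\rho N^2$, there is a monotone $n\times n$ subarray all of whose entries lie in $\Omega$.
\end{theorem}
The proof occupies Appendix~\ref{app:main}.

\begin{remark}
The dependence on $\rho$ is optimal up to the factor $\log n$. Keep each entry independently with probability $N^{-2/(n+1)}$, and then delete one entry from each surviving $n\times n$ subarray. In expectation at least $\frac12N^{2-2/(n+1)}$ entries remain, and they contain no $n\times n$ subarray at all.
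\end{remark}

\paragraph{The method}
We replace the values by their ranks, and call the first $t$ digits of a rank its label. Roughly speaking, a vertical piece is a fairly dense set of entries, supported on many rows, on which the label depends only on the column. A horizontal piece is defined by exchanging rows and columns. Suppose that there is no monotone subarray. We show that a set covered by vertical pieces for $t$ digits is almost covered by horizontal pieces for $t+1$ digits, with the same parameters. Pieces exist trivially for $t=0$ and cannot exist when all digits are read, so this gives a contradiction.

To find a horizontal piece, we keep a set of columns and, for each row, a list of its possible labels. From the vertical pieces we draw $g$ groups of $s=n/g$ rows, such that in many columns all $n$ rows are monotone and each group has a single label. These columns give vectors of $g$ labels. A long increasing chain of such vectors would give a monotone subarray. Hence one label can be predicted from the others, which yields lists of size $2^{O(s\log^2n)}$ when $\rho=1$. The price is that the other $g-1$ labels must be fixed. If $g$ is doubled in each round, then these labels come from the lists of the previous round, and the price is only $O(gs\log^2n)=O(n\log^2n)$ bits. In the last round $s=1$ and the vertical pieces are not used. For this reason the final lists have polynomial size, whatever the density of those pieces was.

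\section{Auxiliary results}\label{sec:aux}

In this section $f$ is injective and $N=K^D$ for integers $K\ge2$ and $D\ge1$. Split $[N]$ into $K$ equal intervals, split each of these in the same way, and continue down to singletons. The resulting intervals are the \emph{nodes} of a tree. The nodes of depths $0,\ldots,D-1$ are \emph{internal}, and each has $K$ \emph{children}.

For a sign $\sigma\in\{+1,-1\}$, a tuple of rows $(x_1,\ldots,x_s)$ is \emph{$\sigma$-monotone in column $y$} if
\[
x_1<\cdots<x_s\quad\text{and}\quad \sigma f(x_1,y)<\cdots<\sigma f(x_s,y).
\]
A sequence of nonempty sets of rows $S_1,\ldots,S_s$ is $\sigma$-monotone in column $y$ if every tuple in $S_1\times\cdots\times S_s$ is.

\subsection{Partitions of a single column}

A nonempty set $R\subseteq[N]$ is \emph{spread} if it lies in an internal node none of whose children contains more than $K^{-1/2}|R|$ elements of $R$.

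\begin{lemma}\label{lem:spread}
If $R\subseteq[N]$, $|R|\ge\theta N$ and $\theta^2N>1$, then $R$ has a spread subset with at least $\theta^2N$ elements.
\end{lemma}
\begin{proof}
Let $J$ be a node that maximizes $|R\cap J|/|J|^{1/2}$. Comparison with the root gives $|R\cap J|\ge|R\cap J|^2/|J|\ge\theta^2N>1$, so $J$ is internal. Comparison with the children of $J$ shows that $R\cap J$ is spread.
\end{proof}

\begin{lemma}\label{lem:blocks}
Let $M\ge2$ be an integer and $q=8M^2$. Let $A$ be a nonempty subset of an internal node $J$, such that no child of $J$ contains more than $|A|/q$ elements of $A$. Then for every column $y$ there are a sign $\sigma$ and sets $B_1,\ldots,B_M\subseteq A$, each of size at least $|A|/(2q^2)$, which are $\sigma$-monotone in column $y$, and no two of which meet the same child of $J$.
\end{lemma}
\begin{proof}
Note that $|A|\ge q$. Group consecutive children of $J$, closing a group as soon as it contains at least $|A|/q$ elements of $A$. This divides $A$ into at most $q$ index classes of size at most $2|A|/q$. Also divide $A$ into at most $q$ value classes of size at most $2|A|/q$, consecutive in the order given by $f(\cdot,y)$.

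A cell is the intersection of an index class and a value class. Call it heavy if it has at least $|A|/(2q^2)$ elements. The heavy cells contain at least half of $A$. Take a maximal family of heavy cells no two of which share a class, and let $p$ be its size. Its $2p$ classes cover all heavy cells, so $4p|A|/q\ge|A|/2$, and $p\ge M^2$. The Erd\H{o}s--Szekeres theorem gives $M$ cells of the family in monotone position.
\end{proof}

Lemma~\ref{lem:blocks} does not let us choose the sign. The next lemma describes the sets in which a prescribed sign is unavailable. Fix an integer $n\ge2$ and $\beta>0$, and put $M=8n^4$. Let $T\subseteq R\subseteq[N]$, and fix a column $y$.
\begin{itemize}
\item A \emph{$\sigma$-ladder} in $T$, relative to $R$, consists of an internal node $J$ and sets $S_1,\ldots,S_n\subseteq T\cap J$ that are $\sigma$-monotone in column $y$ and satisfy $|S_i|\ge\beta|R\cap J|$.
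\item A set of rows is \emph{$\sigma$-free} in column $y$ if it contains no $\sigma$-monotone $M$-tuple whose members lie in $M$ distinct children of one node.
\end{itemize}
Every subset of a $\sigma$-free set is $\sigma$-free.

\begin{lemma}\label{lem:ladder}
Suppose that $D\le n^2$ and that $T$ contains no $\sigma$-ladder relative to $R$. Then $T$ has a $\sigma$-free subset with at least $|T|/2-DK^2\beta|R|$ elements.
\end{lemma}
\begin{proof}
Consider an internal node $J$ that meets $T$. Divide $T\cap J$ into at most $K$ bins of size at most $\lceil|T\cap J|/K\rceil$, consecutive in the order given by $f(\cdot,y)$. A cell is the intersection of a bin and a child of $J$. Call it heavy if it has at least $\beta|R\cap J|$ elements, and light otherwise.

The cells form a table with at most $K$ rows and $K$ columns. Any $n$ heavy cells on one diagonal of slope $\sigma$ would form a $\sigma$-ladder, so there are fewer than $2nK$ heavy cells. Call a bin crowded if it contains at least $8n^3$ heavy cells. There are at most $K/(4n^2)$ crowded bins. If $|T\cap J|\le K$, then the bins are singletons and none is crowded. Otherwise each bin has at most $2|T\cap J|/K$ elements. In both cases the crowded bins contain at most $|T\cap J|/(2n^2)$ elements. The light cells contain at most $K^2\beta|R\cap J|$ elements.

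Delete the crowded bins and the light cells of all nodes simultaneously. Summing over the $D$ depths, we delete at most $|T|/2+DK^2\beta|R|$ elements. Now consider a $\sigma$-monotone tuple of remaining elements that lie in distinct children of a node $J$. Its members lie in distinct heavy cells of $J$, so fewer than $8n^3$ of them lie in any one bin. The tuple meets fewer than $n$ bins, since otherwise $n$ of its cells would form a $\sigma$-ladder. Its length is therefore less than $8n^4=M$.
\end{proof}

\subsection{Prediction in sets without long chains}

A \emph{chain} in $\mathbb Z^g$ is a sequence of vectors that increases strictly in every coordinate. We write $v_{-i}$ for the vector $v$ with its $i$th coordinate removed.

\begin{lemma}\label{lem:chain}
Suppose that a finite set $\mathcal V\subseteq\mathbb Z^g$ contains no chain of $k$ vectors. Then there are sets $\mathcal L_i(z)\subseteq\mathbb Z$ of size at most $k$, for $i\in[g]$ and $z\in\mathbb Z^{g-1}$, such that every $v\in\mathcal V$ satisfies $v_i\in\mathcal L_i(v_{-i})$ for some $i$.
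\end{lemma}
\begin{proof}
Perform $k$ sweeps, each consisting of steps $i=1,\ldots,g$. In step $i$, for each $z$, consider the remaining vectors $v$ with $v_{-i}=z$. If there are any, delete the one with the largest $v_i$, and add this $v_i$ to $\mathcal L_i(z)$. It suffices to show that every vector is deleted.

If $v$ survives a step $i$, then some vector present just before that step has a larger $i$th coordinate and agrees with $v$ elsewhere. Apply this to steps $g,g-1,\ldots,1$ in turn. It follows that a vector surviving a sweep is smaller in every coordinate than some vector present before the sweep. A vector surviving all $k$ sweeps would thus start a chain of $k+1$ vectors.
\end{proof}

\section{Discussion}\label{sec:disc}

We have determined $\log M_2(n)$ up to a factor $O(\log^2n)$. Both extra logarithms come from the $\log n$ rounds of the prediction argument. Each round loses a polynomial factor in density, and the numbers of bits spent on the columns add up over the rounds. We do not know whether $\log M_2(n)=\Theta(n\log n)$.

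\citet{FG} also studied lexicographic subarrays, which are monotone subarrays whose values are ordered first by one coordinate and then by the other. They showed that every monotone array with distinct values and side $2n^2$ has a lexicographic $n\times n$ subarray. By Theorem~\ref{thm:full}, side $2^{O(n^2\log^3n)}$ therefore suffices for every array with distinct values. The subarrays built in our intermediate rounds need not be lexicographic, so the method does not give a nearly linear exponent for that problem.

Our results concern $d=2$ only. The proof samples the $g$ groups of rows independently, whereas for $d\ge3$ the corresponding lines must form a grid.

\appendix
\section{Proof of Theorem \ref{thm:dense}}\label{app:main}

\subsection{The parameters}

By adjusting $c$, we may assume that $n=2^\lambda$, where the integer $\lambda$ exceeds a sufficiently large absolute constant. Put
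\[
Q=\bigl\lceil\max\{n^{20\lambda},1/\rho\}\bigr\rceil,\quad \delta=1/Q,\quad M=8n^4,\quad q=8M^2,\quad \varepsilon=n^{-3},\quad \kappa=n^{-17},
\]
\[
K=Q^{1300},\quad \beta=\delta^{4000},\quad \gamma=\delta^{5000},\quad \tau=\gamma^{6n(\lambda+1)},\quad D=30000\,n(\lambda+1).
\]
Since $n$ is large, $\kappa\le1/(2q^2)$, $q\le Q$ and $2600D\le n^2$. Moreover, $\log K^D=O\bigl(n\lambda(\lambda^2+\log(1/\rho))\bigr)$. By averaging, a larger array has a $K^D\times K^D$ subarray in which $\Omega$ has density at least $\rho$. So we may assume that
\[
N=K^D=\tau^{-1300}.
\]
We use the tree of Section~\ref{sec:aux} on the rows and on the columns.

Replace the values of $f$ by their ranks $0,\ldots,N^2-1$, breaking ties arbitrarily. A subarray that is monotone for the ranks is monotone for the original values. Write each rank with $t_{\max}=2600D$ digits in base $Q$. For $0\le t\le t_{\max}$, let
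\[
V_t(x,y)=\bigl\lfloor f(x,y)/Q^{\,t_{\max}-t}\bigr\rfloor
\]
be the number formed by the first $t$ digits. Then $V_0=0$, $V_{t_{\max}}=f$, and each $V_t$ is a nondecreasing function of $f$.

Suppose, for a contradiction, that $\Omega$ contains no monotone $n\times n$ subarray. For a set of entries $\Gamma$, write $\Gamma_y=\{x:(x,y)\in\Gamma\}$.

\subsection{The choice of a subarray}

There are four \emph{directions}: $(\mathrm{column},\sigma)$ and $(\mathrm{row},\sigma)$, for $\sigma=\pm1$. A set of entries $\Gamma$ \emph{avoids} $(\mathrm{column},\sigma)$ if $\Gamma_y$ is $\sigma$-free in column $y$ for every $y$. Avoidance of $(\mathrm{row},\sigma)$ is defined by transposition. A direction avoided by $\Gamma$ is avoided by all its subsets.

A \emph{patch of level $j$} is a triple $(R,C,\Gamma)$ with $\Gamma\subseteq\Omega\cap(R\times C)$ and
\[
|R|,|C|\ge\tau^{5^j}N,\qquad |\Gamma|\ge\delta^{5^j}|R||C|.
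\]
The triple $([N],[N],\Omega)$ is a patch of level 0. Let $j\in\{0,\ldots,4\}$ be the largest integer for which some patch $(R^*,C^*,\Gamma^*)$ of level $j$ avoids at least $j$ directions. Call a direction \emph{admissible} if $\Gamma^*$ does not avoid it. By the maximality of $j$,
\begin{equation}\label{eq:max}
\text{no patch of level $j+1$ with $\Gamma\subseteq\Gamma^*$ avoids an admissible direction.}
\end{equation}

Put $\alpha=\delta^{5^j}$, $a=\alpha/2$ and $\eta=a\delta$, so that $\eta\ge\delta^{627}$. Using Lemma~\ref{lem:spread}, remove disjoint spread sets of size at least $(\alpha\tau^{5^j}/4)^2N$ from $R^*$ until fewer than $\alpha|R^*|/4$ rows remain. Do the same with $C^*$. At least $a|R^*||C^*|$ entries of $\Gamma^*$ lie in products of removed sets. Hence there are spread sets $R_0$ and $C_0$ such that $\Omega_0=\Gamma^*\cap(R_0\times C_0)$ satisfies
\begin{equation}\label{eq:base}
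\mu(\Omega_0)\ge a,\qquad |R_0|,|C_0|\ge\delta^{1251}\tau^{2\cdot5^j}N\ge\tau^{-49},
\end{equation}
where $\mu(\Gamma)=|\Gamma|/(|R_0||C_0|)$. Let $J_0$ be the node which shows that $R_0$ is spread.

A \emph{vertical $t$-piece} is a set $\Pi\subseteq\Omega_0$ with the following properties.
\begin{enumerate}
\item In each column, $V_t$ is constant on the entries of $\Pi$.
\item Each row that meets $\Pi$ contains at least $\eta|C_0|$ entries of $\Pi$.
\item The set $R_\Pi$ of rows that meet $\Pi$ has size at least $\tau|R_0|$.
\end{enumerate}
A \emph{horizontal $t$-piece} is defined by exchanging rows with columns and $R_0$ with $C_0$. The setting is symmetric under this exchange, so the next two lemmas also hold in transposed form.

\subsection{Sampling groups of rows}

Fix $t<t_{\max}$, and write $V=V_{t+1}$. We call $V(x,y)$ the \emph{label} of $(x,y)$. A tuple $G$ of rows \emph{$\sigma$-fits} an entry $(x,y)\in\Omega_0$ if it is $\sigma$-monotone in column $y$, and every row $x'$ of $G$ lies in the same child of $J_0$ as $x$ and satisfies $(x',y)\in\Omega_0$ and $V(x',y)=V(x,y)$. Put $p_1=1$, and $p_s=\gamma^s$ for $s\ge2$. It is essential that the distributions in the next lemma do not depend on the column.

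\begin{lemma}\label{lem:sample}
Let $\Gamma$ be a union of disjoint vertical $t$-pieces. There are a set $\Gamma'\subseteq\Gamma$ with $\mu(\Gamma\setminus\Gamma')\le2\varepsilon a$, and probability distributions $\pi_{x,s}$ on $s$-tuples of rows, for $x\in R_0$ and $1\le s\le n$, such that
\[
\pi_{x,s}\{G: G\text{ $\sigma$-fits }(x,y)\}\ge p_s
\]
whenever $(x,y)\in\Gamma'$ and $(\mathrm{column},\sigma)$ is admissible.
\end{lemma}
\begin{proof}
The pieces are disjoint, so each row meets at most $1/\eta$ of them. Consider triples $u=(\Pi,I,b)$, where $\Pi$ is one of the pieces, $I$ is a child of $J_0$, and $b\in\{0,\ldots,Q-1\}$. Put $R_u=R_\Pi\cap I$, and
\[
T_{u,y}=\{x\in R_u:\ (x,y)\in\Pi,\text{ and digit number $t+1$ of $f(x,y)$ is }b\}.
\]
For each $y$, the sets $T_{u,y}$ partition $\Gamma_y$, and $V(\cdot,y)$ is constant on each of them. Let $\theta=\varepsilon a\eta\delta/8$. Then
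\begin{equation}\label{eq:theta}
\theta\ge\alpha^2\delta^3\ge\max\{\alpha^5,\delta^{1253}\},\qquad DK^2\beta\le\theta,
\end{equation}
and
\begin{equation}\label{eq:rows}
\theta\sum_u|R_u|=\theta Q\sum_\Pi|R_\Pi|\le\frac{\theta Q}{\eta}|R_0|=\frac{\varepsilon a}{8}|R_0|.
\end{equation}

Fix an admissible direction $(\mathrm{column},\sigma)$. From each $T_{u,y}$, repeatedly remove the elements of a $\sigma$-ladder relative to $R_u$, until none is left. Let $U_\sigma\subseteq\Gamma$ be the set of entries that are never removed. We claim that $\mu(U_\sigma)\le\varepsilon a$.

Suppose not. Apply Lemma~\ref{lem:ladder} to the remainder of each $T_{u,y}$, and collect the resulting subsets over $y$. This gives sets $F_u\subseteq\Omega_0\cap(R_u\times C_0)$ that avoid $(\mathrm{column},\sigma)$. By \eqref{eq:theta} and \eqref{eq:rows},
\[
\sum_u\mu(F_u)\ge\frac{\mu(U_\sigma)}2-DK^2\beta\sum_u\frac{|R_u|}{|R_0|}>\frac{3\varepsilon a}8.
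\]
Call $u=(\Pi,I,b)$ small if $|R_u|<\theta|R_\Pi|/K$. Each piece belongs to $KQ$ triples, so by \eqref{eq:rows} the small triples contribute at most $\varepsilon a/8$ to this sum. By \eqref{eq:rows} again, the triples with $|F_u|<\theta|R_u||C_0|$ contribute at most $\varepsilon a/8$. Hence some triple $u$ is of neither kind. For this triple, $|F_u|\ge\alpha^5|R_u||C_0|$, and
\[
|R_u|\ge\frac{\theta\tau}{K}|R_0|\ge\delta^{3804}\tau^{1+2\cdot5^j}N\ge\tau^{5^{j+1}}N.
\]
Also $|C_0|\ge\tau^{5^{j+1}}N$ by \eqref{eq:base}. Thus $(R_u,C_0,F_u)$ is a patch of level $j+1$, contrary to \eqref{eq:max}. The claim follows. Let $\Gamma'$ be obtained from $\Gamma$ by deleting the sets $U_\sigma$, of which there are at most two.

If $s=1$, or if $x$ meets no piece, let $\pi_{x,s}$ be the point mass at $(x,\ldots,x)$. This settles the case $s=1$. Otherwise, choose uniformly a piece $\Pi$ that meets row $x$, and choose uniformly one of the $D$ internal nodes $J$ that contain $x$. Let $I$ be the child of $J_0$ that contains $x$, and draw $s$ rows independently and uniformly from $R_\Pi\cap I\cap J$. Let $\pi_{x,s}$ be the law of this tuple.

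Let $(x,y)\in\Gamma'$, and let $(\mathrm{column},\sigma)$ be admissible. Then $x$ belongs to a $\sigma$-ladder $(J;S_1,\ldots,S_n)$ removed from some $T_{(\Pi,I,b),y}$. With probability at least $(\eta/D)\beta^s\ge\gamma^s$, we choose this piece and this node, and draw a tuple in $S_1\times\cdots\times S_s$. Every such tuple $\sigma$-fits $(x,y)$.
\end{proof}

\subsection{Predicting the labels}

\begin{lemma}\label{lem:predict}
Let $\Gamma'$ be as in Lemma~\ref{lem:sample}. Every $\Delta\subseteq\Gamma'$ with $\mu(\Delta)\ge\varepsilon a$ contains a horizontal $(t+1)$-piece.
\end{lemma}
\begin{proof}
For $0\le r\le\lambda+1$, put $\nu_r=\frac12\varepsilon a\,n^{-19r}$. Since $\delta\le n^{-20\lambda}$ and $\eta\ge\delta^{627}$,
\begin{equation}\label{eq:nu}
\nu_r\ge8n^3\eta,\qquad \nu_r\ge qK^{-1/2},\qquad \kappa\nu_r\ge8n^3\gamma.
\end{equation}
For $r\ge1$, put $H_r=4n^3/p_{n/2^{r-1}}$. At each stage $r=0,\ldots,\lambda+1$ we construct a set of columns $Y_r$, sets $A_y\subseteq\Delta_y$ for $y\in Y_r$, and lists of labels $L(x)$ for $x\in R_0$, such that:
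\begin{enumerate}
\item[(a)] $|Y_r|\ge\nu_0\gamma^{5nr}|C_0|$, and $|A_y|\ge\nu_r|R_0|$ for all $y\in Y_r$;
\item[(b)] $V(x,y)\in L(x)$ for all $y\in Y_r$ and $x\in A_y$;
\item[(c)] $|L(x)|\le H_r$ for all $x$, if $r\ge1$.
\end{enumerate}
At stage 0, let $Y_0$ consist of the columns with $|\Delta_y|\ge\nu_0|R_0|$, let $A_y=\Delta_y$, and let every list contain all labels. Property (a) holds because $\mu(\Delta)\ge2\nu_0$.

Suppose that stage $r\le\lambda$ has been constructed. Put $g=2^r$ and $s=n/g$. If $r\ge1$, then $H_r=4n^3\gamma^{-2s}$, and \eqref{eq:nu} gives
\begin{equation}\label{eq:cost}
\frac{\kappa\nu_r}{2H_r}\ge\gamma^{2s+1},\qquad \frac{\kappa\nu_rp_s}{H_r}\ge\gamma^{4s}.
\end{equation}
Since $R_0$ is spread and $\nu_r\ge qK^{-1/2}$, Lemma~\ref{lem:blocks} applies to each $A_y$ with the node $J_0$. It gives a sign $\sigma(y)$ and blocks $B_{y,1},\ldots,B_{y,M}\subseteq A_y$, each of size at least $\kappa\nu_r|R_0|$. The blocks show that $\Gamma^*_y$ is not $\sigma(y)$-free. Hence $(\mathrm{column},\sigma(y))$ is admissible. Call $y$ \emph{flat} if $r\ge1$ and $V(\cdot,y)$ is constant on one of its blocks.

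\paragraph{Case 1: at least half of the columns of $Y_r$ are flat.}
For each flat column, choose a block with a constant label. By (b), this label occurs in at least $\kappa\nu_r|R_0|$ lists. By (c), at most $H_r/(\kappa\nu_r)$ labels occur that often. So one label $v$ is chosen by a fraction at least $\kappa\nu_r/(2H_r)\ge\gamma^{5n}$ of the columns of $Y_r$. Let $Y_{r+1}$ be this set of columns, replace each $A_y$ by the chosen block, and replace every list by $\{v\}$. Then (a)--(c) hold at stage $r+1$.

\paragraph{Case 2: fewer than half of the columns of $Y_r$ are flat.}
There is a set $Y\subseteq Y_r$ of at least $|Y_r|/4$ columns that are not flat and have the same sign $\sigma$. For $y\in Y$ and $i\in[g]$, put $A_{y,i}=B_{y,2i-1}$. For $i<g$ we have
\begin{equation}\label{eq:sep}
\sigma V(x,y)<\sigma V(x',y)\qquad\text{for all }x\in A_{y,i},\ x'\in A_{y,i+1}.
\end{equation}
Indeed, $V$ is a nondecreasing function of $f$, and equality would make $V(\cdot,y)$ constant on $B_{y,2i}$.

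Let $\omega=(\omega_1,\ldots,\omega_g)$, where $\omega_i=(x_i,G_i)$ consists of a row $x_i\in R_0$ and an $s$-tuple of rows $G_i$. Say that $\omega_i$ \emph{suits} $y$ if $x_i\in A_{y,i}$ and $G_i$ $\sigma$-fits $(x_i,y)$. Let $E(\omega)$ be the set of $y\in Y$ suited by all of $\omega_1,\ldots,\omega_g$, and put
\[
v^\omega(y)=\bigl(V(x_1,y),\ldots,V(x_g,y)\bigr).
\]

We claim that $\{v^\omega(y):y\in E(\omega)\}$ contains no chain of $n^2$ vectors. Let $y\in E(\omega)$. The tuples $G_1,\ldots,G_g$ lie in distinct children of $J_0$, in increasing order. Each is $\sigma$-monotone in column $y$, and by \eqref{eq:sep} so is their concatenation, which consists of $gs=n$ rows. Now suppose that $y_1,\ldots,y_{n^2}\in E(\omega)$ give a chain. For every row $x'$ of $G_i$, the label $V(x',y_k)=V(x_i,y_k)$ increases strictly with $k$, and therefore so does $f(x',y_k)$. By the Erd\H{o}s--Szekeres theorem, the sequence of distinct integers $y_1,\ldots,y_{n^2}$ has a monotone subsequence of length $n$. These $n$ columns and the $n$ rows form a monotone subarray inside $\Omega_0$, contrary to our assumption. This proves the claim. Let $\mathcal L_i^\omega(z)$ be the sets given by Lemma~\ref{lem:chain}, each of size at most $n^2$.

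We compare two kinds of product measures on $\omega$. Under $P$, each $x_i$ is uniform on $R_0$, and $G_i$ has law $\pi_{x_i,s}$. Under $P_y$, for $y\in Y$, each $x_i$ is uniform on $A_{y,i}$, and $G_i$ has law $\pi_{x_i,s}$ conditioned on $\sigma$-fitting $(x_i,y)$. By Lemma~\ref{lem:sample}, the law of each $\omega_i$ under $P_y$ is at most $(\kappa\nu_rp_s)^{-1}$ times its law under $P$.

Under $P_y$ we always have $y\in E(\omega)$. Since $g\le n$, there is an index $i=i(y)$ for which the event
\begin{equation}\label{eq:event}
V(x_i,y)\in\mathcal L_i^\omega\bigl(v^\omega(y)_{-i}\bigr)
\end{equation}
has $P_y$-probability at least $1/n$. Fix an index $i$ that equals $i(y)$ for at least $|Y|/n$ columns, and consider only these columns. Call $\omega_{-i}$ \emph{useful} for $y$ if all its coordinates suit $y$, and the conditional $P_y$-probability of \eqref{eq:event} given $\omega_{-i}$ is at least $1/(2n)$. Then $\omega_{-i}$ is useful for $y$ with $P_y$-probability at least $1/(2n)$, and hence with $P$-probability at least $(\kappa\nu_rp_s)^{g-1}/(2n)$.

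The measure $P$ does not depend on $y$. By averaging, we can fix one $\omega_{-i}$ that is useful for at least $(\kappa\nu_rp_s)^{g-1}|Y_r|/(8n^2)$ columns. For these columns, (b) shows that $v^\omega(y)_{-i}\in\prod_{k\ne i}L(x_k)$. Let $z$ be the most frequent value of this vector, and let $Y_{r+1}$ be the set of these columns where it occurs. If $r\ge1$, then by (c) and \eqref{eq:cost},
\[
\frac{|Y_{r+1}|}{|Y_r|}\ge\frac1{8n^2}\Bigl(\frac{\kappa\nu_rp_s}{H_r}\Bigr)^{g-1}\ge\frac{\gamma^{4n}}{8n^2}\ge\gamma^{5n}.
\]
If $r=0$, then $z$ is the empty vector, and the ratio is at least $1/(8n^2)\ge\gamma^{5n}$.

It remains to define the new lists. Write $\mathcal L(x,G)$ for $\mathcal L_i^\omega(z)$, where $\omega_i=(x,G)$ and $\omega_{-i}$ is as fixed above. Put
\[
w_x(v)=\pi_{x,s}\{G:v\in\mathcal L(x,G)\},\qquad L'(x)=\{v:w_x(v)\ge p_s/(4n)\}.
\]
Since $\sum_vw_x(v)\le n^2$, we have $|L'(x)|\le4n^3/p_s=H_{r+1}$.

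Let $y\in Y_{r+1}$. For $x\in A_{y,i}$, let $\phi(x)$ be the $\pi_{x,s}$-probability that $V(x,y)\in\mathcal L(x,G)$, conditional on $G$ $\sigma$-fitting $(x,y)$. Usefulness says that the mean of $\phi$ over $A_{y,i}$ is at least $1/(2n)$. Therefore the set $A_y'=\{x\in A_{y,i}:\phi(x)\ge1/(4n)\}$ satisfies
\[
|A_y'|\ge\frac{|A_{y,i}|}{4n}\ge\frac{\kappa\nu_r}{4n}|R_0|\ge\nu_{r+1}|R_0|.
\]
For $x\in A_y'$, Lemma~\ref{lem:sample} gives $w_x(V(x,y))\ge p_s\phi(x)\ge p_s/(4n)$, so $V(x,y)\in L'(x)$. Thus $Y_{r+1}$, $A_y'$ and $L'$ satisfy (a)--(c) at stage $r+1$.

\paragraph{The last stage.}
At stage $\lambda+1$ the lists have size at most $4n^3/p_1=4n^3$. Choose a label $v(x)$ uniformly from each nonempty list. For $y\in Y_{\lambda+1}$, the fraction of $x\in A_y$ with $V(x,y)=v(x)$ has expectation at least $1/(4n^3)$. So it is at least $1/(8n^3)$ with probability at least $1/(8n^3)$. Fix a choice of labels for which it is at least $1/(8n^3)$ on a set $Y'$ of at least $|Y_{\lambda+1}|/(8n^3)$ columns, and put
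\[
\Pi=\{(x,y):y\in Y',\ x\in A_y,\ V(x,y)=v(x)\}\subseteq\Delta.
\]
The label is constant on each row of $\Pi$. By \eqref{eq:nu}, each column of $Y'$ contains at least $\nu_{\lambda+1}|R_0|/(8n^3)\ge\eta|R_0|$ entries of $\Pi$, and
\[
|Y'|\ge\frac{\nu_0}{8n^3}\,\gamma^{5n(\lambda+1)}|C_0|\ge\gamma^{5n(\lambda+1)+1}|C_0|\ge\tau|C_0|.
\]
Hence $\Pi$ is a horizontal $(t+1)$-piece.
\end{proof}

\subsection{The induction on the number of digits}

We show that for each $t=0,\ldots,t_{\max}$ there is a family of disjoint $t$-pieces, vertical for even $t$ and horizontal for odd $t$, whose union $\Gamma^{(t)}$ satisfies
\begin{equation}\label{eq:ind}
\mu(\Gamma^{(t)})\ge\bigl(\tfrac12-3t\varepsilon\bigr)a.
\end{equation}

For $t=0$, take the entries of $\Omega_0$ in those rows that contain at least $a|C_0|/2$ entries of $\Omega_0$. This set has measure at least $a/2$, so it meets at least $a|R_0|/2$ rows. Since $V_0$ is constant and $a/2\ge\eta\ge\tau$, it is a vertical $0$-piece.

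Suppose that \eqref{eq:ind} holds for an even $t<t_{\max}$. Apply Lemma~\ref{lem:sample} to $\Gamma^{(t)}$ to obtain $\Gamma'$. By Lemma~\ref{lem:predict}, we can remove horizontal $(t+1)$-pieces from $\Gamma'$, one after another, until the remainder has measure less than $\varepsilon a$. The union of these pieces has measure at least $\mu(\Gamma^{(t)})-3\varepsilon a$, as required. For odd $t$ we use the transposed lemmas.

The number $t_{\max}$ is even, and $3t_{\max}\varepsilon\le3/n<1/2$. So there is a vertical $t_{\max}$-piece $\Pi$. Since $V_{t_{\max}}=f$ is injective, $\Pi$ has at most one entry in each column, and $|\Pi|\le|C_0|$. On the other hand, the definition of a piece and \eqref{eq:base} give
\[
|\Pi|\ge\eta\tau|R_0||C_0|\ge\tau^{-47}|C_0|>|C_0|.
\]
This contradiction proves Theorem~\ref{thm:dense}. \qed

\section{Proof of Theorem \ref{thm:full}}\label{app:full}

The upper bound follows from Theorem~\ref{thm:dense} with $\rho=1$. For the lower bound, let $N=\lfloor\sqrt{n!}\rfloor$, and fill an $N\times N$ array with independent uniform values from $[0,1]$. The rows of a given $n\times n$ subarray are all increasing or all decreasing with probability $2(n!)^{-n}$. The expected number of monotone $n\times n$ subarrays is therefore at most
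\[
2\binom Nn^2(n!)^{-n}\le\frac{2N^{2n}}{(n!)^{n+2}}\le\frac2{(n!)^2}<1.
\]
Hence some array has none, and $M_2(n)\ge N+1>\sqrt{n!}$. \qed

\end{document}
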